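# Trace formulas for sub-Laplacians on contact and fat manifolds: closed geodesics, the pointwise Weyl law and Reeb periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Duistermaat–Guillemin trace formula for the sub-Laplacian of every closed sub-Riemannian manifold with a fat distribution. This includes contact manifolds of every dimension with arbitrary metrics; Melrose proved the three-dimensional case in 1984. We also prove a pointwise Weyl law whose remainder is optimal in corank at least two, and optimal up to logarithms in corank one. Finally, we prove the deformation form of Colin de Verdière's conjecture that Reeb periods are spectral invariants, for simple nondegenerate periods.

## 1. Results

Let $M$ be a closed connected manifold with a smooth positive density $\mathrm{vol}$. Let $D\subset TM$ be a subbundle of rank $m$ and corank $k\ge1$, with a metric $g$. Let $\Sigma\subset T^*M\setminus0$ be the annihilator of $D$. We assume throughout that $D$ is **fat**:

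$$(X,Y)\mapsto \xi([X,Y])\quad\text{is nondegenerate on }D_x\text{ for every }(x,\xi)\in\Sigma .$$

Equivalently, $\Sigma$ is symplectic. For $k=1$ this says that $D$ is a contact structure. Quaternionic contact structures and H-type foliations give examples with $k>1$. A fat distribution has step two, and the Hausdorff dimension of $M$ is $Q=m+2k$.

Let $L=\nabla_D^*\nabla_D$ be the sub-Laplacian and $P=\sqrt L$. Let $\phi_j$ be an orthonormal eigenbasis of $L$, with eigenvalues $\lambda_j=\mu_j^2$. Put

$$N(x,\lambda)=\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2,\qquad N(\lambda)=\#\{j:\lambda_j\le\lambda\}.$$

Let $p(x,\xi)$ be the $g$-norm of the restriction of $\xi$ to $D_x$. A *closed geodesic* $\gamma$ is a periodic orbit, possibly iterated, of the Hamiltonian flow of $p$ on $\{p=1\}$. It has a length $\ell_\gamma$, a primitive length $\ell_\gamma^\#$, a linearized Poincaré map $\mathcal P_\gamma$ and a Maslov index $\sigma_\gamma$. It is *nondegenerate* if $\det(I-\mathcal P_\gamma)\ne0$.

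### Previous results

*Trace formulas.* Baudoin [Ba] obtains an exact Selberg formula on compact quotients of $SL(2,\mathbb R)$ by separation of variables. In the absence of symmetry, the analogue of Selberg's formula is the wave trace formula of Duistermaat and Guillemin [DG]. Their proof does not apply to $L$, because $\{p=1\}$ is not compact.

Melrose [Me1] proved the wave trace formula when $\Sigma$ is symplectic of codimension two, which here means contact manifolds of dimension three. Colin de Verdière [C1] gave another proof. Savale [Sa] treated quasi-contact four-manifolds, which are not fat, up to the length of the shortest closed abnormal curve. These proofs use Birkhoff normal forms with one transverse frequency. In higher dimensions there are several frequencies, which may cross and resonate.

*Weyl laws.* Métivier [Mé] proved $N(x,\lambda)\sim c(x)\lambda^{Q/2}$ with $c(x)>0$; see also [MS, CHT2]. The short-time wave trace, where known [Me1, Sa], gives the remainder $O(\lambda^{(Q-1)/2})$ for $N(\lambda)$. Better remainders are known for explicit models [St]. Ivrii [Iv] studies eigenvalue counting for operators with symplectic degeneracies. The estimate for $N(\lambda)$ below may overlap with his results, so in Theorem B we claim only the pointwise law as new.

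*Reeb periods.* In dimension three, the Reeb flow governs most eigenfunctions [CHT1]. Colin de Verdière conjectured that its periods are spectral invariants [C3], and asked at least for a rigidity theorem [C2, §1]. Bellini [Be] confirmed the conjecture within the class of irregular K-contact three-manifolds.

### New results

Write $\hat\rho(t)=\int\rho(s)e^{-its}\,ds$. All expansions are for $\mu\to+\infty$.

**Theorem A (trace formula).**

1. For each $T$, the closed geodesics of length at most $T$ fill a compact subset of $\{p=1\}$. The singular support of $\operatorname{Tr}e^{-itP}$ is contained in $\{0\}\cup\{\pm\ell_\gamma\}$.

2. Let $\hat\rho\in C_c^\infty((0,\infty))$, and suppose that the closed geodesics with length in $\operatorname{supp}\hat\rho$ are nondegenerate. Then
$$\sum_j\rho(\mu-\mu_j)\sim\frac1{2\pi}\sum_\gamma\frac{\ell_\gamma^\#\, i^{-\sigma_\gamma}e^{i\mu\ell_\gamma}}{|\det(I-\mathcal P_\gamma)|^{1/2}}\Big(\hat\rho(\ell_\gamma)+\sum_{l\ge1}c_{\gamma,l}(\rho)\mu^{-l}\Big).$$

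3. There is $t_0>0$ such that, if $\hat\rho\in C_c^\infty((-t_0,t_0))$ equals $1$ near $0$, then uniformly in $x$
$$\sum_j\rho(\mu-\mu_j)|\phi_j(x)|^2\sim\sum_{l\ge0}a_l(x)\mu^{Q-1-2l}.$$

**Theorem B (Weyl law).** Uniformly in $x$,

$$N(x,\lambda)=c(x)\lambda^{Q/2}+\begin{cases}O(\lambda^{Q/2-1}),&k\ge2,\\ O(\lambda^{Q/2-1}\log^2\lambda),&k=1.\end{cases}$$

For $k=1$, the remainder for $N(\lambda)$ is $O(\lambda^{Q/2-1}\log\lambda)$.

In particular $\|\phi_j\|_\infty=O(\lambda_j^{(Q-2)/4})$, with an extra factor $\log\lambda_j$ if $k=1$.

The exponent in Theorem B is optimal. For the quaternionic Hopf distribution on $S^{4n+3}$, all eigenvalues are integers, so $N(\lambda)$ has jumps of order at least $\lambda^{Q/2-1}$. For $k=1$ an unbounded factor is necessary. Indeed, on the standard $S^3$ the eigenvalues are $(2a+1)(2b+1)-1$, with $a,b\ge 0$, each counted $a+b+1$ times. The multiplicity of an even integer $\lambda$ is thus the sum of the divisors of $\lambda+1$, which is not $O(\lambda)$.

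Now let $D$ be a co-oriented contact structure of rank $2n$. Normalize its contact form $\alpha$ by $b_1+\dots+b_n=1$, where $\pm ib_j$, with $b_j>0$, are the eigenvalues of $d\alpha|_D$ relative to $g$. In dimension three this is the usual normalization. Call $T$ a *simple period* if exactly one closed Reeb orbit, iterates included, has period $T$, and this orbit is nondegenerate.

**Theorem C (Reeb periods).** Let $(g_s,\mathrm{vol}_s)$, $0\le s\le1$, be a family on $(M,D)$ that is continuous in the $C^\infty$ topology and has isospectral sub-Laplacians. Let $\alpha_s$ be the normalized contact forms.

1. A simple period of one $\alpha_s$ is a Reeb period of every $\alpha_s$. In particular, if all periods of $\alpha_0$ and $\alpha_1$ are simple, then $\alpha_0$ and $\alpha_1$ have the same periods.

2. Suppose that the family is smooth, the Reeb flows are Anosov, and all periods of $\alpha_0$ are simple. Then $\Phi_s^*\alpha_s=\alpha_0$ for an isotopy $\Phi_s$ of $M$.

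Nothing is assumed about the geodesic flows. We do not prove the conjecture for isospectral pairs that are not joined by an isospectral path.

### Method

Theorems A and B follow from Proposition 5. It says that a wave issued from a point, with energy $\mu^2$ and ordinary frequency $\nu$, does not return to that point before time $c\nu/\mu$. The proof uses a positive commutator and no normal form.

The commutator method is Mourre's [Mo], in the form of velocity bounds [HSS]. Using a slow drift to reach long times is an idea from Ivrii's work on magnetic operators [Iv]. Theorem C combines a Grushin reduction [BdM, Sj] with a spectral gap argument like that of Popov and Topalov [PT]. Its second part follows the scheme of [GK].

## 2. Conventions and cited facts

Using a partition of unity, choose finitely many global sections $X_i$ of $D$ such that

$$L=\sum Y_i^*Y_i,\qquad Y_i=-iX_i .$$

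Let $h_i$ be the symbol of $Y_i$, so $p^2=\sum h_i^2$. The $h_i$ generate the ideal of functions vanishing on $\Sigma$. Write $Y^I$ for a product of $|I|$ of the $Y_i$. Our Poisson bracket is $\{a,b\}=\partial_\xi a\,\partial_xb-\partial_xa\,\partial_\xi b$.

We use the standard semiclassical calculus [Zw]. All pseudodifferential operators have classical symbols, and $\mathrm{WF}$ denotes the microsupport. We quantize real symbols to self-adjoint operators, in such a way that $\mathrm{Op}(q)$ is microlocally $0$ or $1$ on any open set where $q$ is. We also use three known results.

**(F1) Subelliptic estimates.** One has $\|Y^Iu\|\lesssim\|(1+L)^lu\|$ for $|I|\le2l$ [RS]. For a compact smooth family of Hörmander sub-Laplacians on a closed manifold, there is $\varkappa>0$ such that $(1+L)^{-1}:H^s\to H^{s+\varkappa}$ is uniformly bounded for each $s$ [Ko]. In particular $N(x,\lambda)$ grows at most polynomially.

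**(F2) Finite speed** [Me2]. The kernel of $\cos tP$ is supported where the sub-Riemannian distance is at most $|t|$.

**(F3) The compactly microlocalized trace formula** [DG, Mei, PU]. Let $R$ be a self-adjoint $\hbar$-pseudodifferential operator with principal symbol $r$, or $\hbar$ times a nonnegative elliptic classical operator of order one. Let $C$ have compact microsupport, with $dr\neq0$ on $\mathrm{WF}(C)\cap\{r=1\}$. Let $\hat\rho\in C_c^\infty(\mathbb R\setminus0)$.

Modulo $O(\hbar^\infty)$, the only contributions to $\operatorname{Tr}[\rho((1-R)/\hbar)C]$ come from periodic orbits in $\{r=1\}$ that meet $\mathrm{WF}(C)$ and have period in $\operatorname{supp}\hat\rho$. A nondegenerate orbit of period $T$, near which $C=1$ microlocally, contributes a full expansion in $\hbar$ with leading term

$$\frac{T^\#\hat\rho(T)}{2\pi|\det(I-\mathcal P_\gamma)|^{1/2}}\;i^{-\sigma_\gamma}\exp\Big(\frac i\hbar\oint_\gamma\xi\,dx-i\int_\gamma r_{\rm sub}\,dt\Big).$$

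Twisting by a flat unitary line bundle changes only the phase.

## 3. An abstract propagation lemma

**Lemma 1.** Let $H,G,W$ be bounded self-adjoint operators with $W\ge0$. Suppose that, for some $\theta\in\mathbb R$,

$$i[H,G]+W\ge\theta,\qquad \|\mathrm{ad}_G^jH\|+\|\mathrm{ad}_G^jW\|\le M_j\quad(j\ge0).$$

Let $S\ge1$, $0\le\sigma\le S$, $\epsilon>0$, and $b\le a+\theta\sigma-\epsilon S$. Then for every $K$ and $u$,

$$\|1_{G\le b}\,e^{-i\sigma H}u\|\le C_KS^{-K}\|u\|+\|1_{G<a}u\|+S\sup_{0\le\tau\le\sigma}\|We^{-i\tau H}u\| .$$

The constant $C_K$ depends only on $K$, $\epsilon$ and the $M_j$.

*Proof.* Put $\eta=S^{-1/2}$ and $V=H-i\eta W$. Then $e^{-i\sigma V}$ is a contraction. By Duhamel's formula, $\|(e^{-i\sigma V}-e^{-i\sigma H})u\|$ is at most the last term in the statement. It therefore suffices to show

$$1_{G\le b}\,e^{-i\sigma V}1_{G\ge a}=O(S^{-\infty}).$$

All derivatives of $V(s)=e^{isG}Ve^{-isG}$ are bounded. Choose $\varrho$ with $\hat\varrho\in C_c^\infty$ equal to $1$ near $0$, and set $\tilde V=\int V(\eta s)\varrho(s)\,ds$. The higher moments of $\varrho$ vanish, so $\tilde V-V=O(\eta^\infty)$. By Duhamel's formula we may replace $V$ by $\tilde V$.

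For real $\tau$,
$$e^{i\tau G}\tilde Ve^{-i\tau G}=\int V(\eta s)\varrho(s-\tau/\eta)\,ds.$$
Both sides are entire in $\tau$. At $\tau=i\eta$, Taylor's formula gives

$$e^{-\eta G}\tilde Ve^{\eta G}=V+i\eta V'(0)+O(\eta^2)=H-i\eta\big(W+i[H,G]\big)+O(\eta^2).$$

Since $\eta^2\sigma\le1$, we get $\|e^{-\eta G}e^{-i\sigma\tilde V}e^{\eta G}\|\lesssim e^{-\theta\eta\sigma}$. Hence

$$\|1_{G\le b}\,e^{-i\sigma\tilde V}1_{G\ge a}\|\lesssim e^{\eta(b-a-\theta\sigma)}\le e^{-\epsilon\sqrt S}.\qquad\square$$

## 4. Adapted symbols

Call a real smooth function $q$ on an open subset of $T^*M\setminus0$ **adapted** if $\{h_i,q\}=0$ on $\Sigma$ for all $i$. Equivalently, $\{h_i,q\}=\sum_jc_{ij}h_j$ with smooth $c_{ij}$. Products and smooth functions of adapted functions are adapted. Fatness supplies enough such functions.

**Lemma 2.** Each $x\in M$ has a neighbourhood $O$ with the following properties.

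1. If $\mathcal K$ is a compact subset of an open set $\mathcal O\subset T^*O\setminus0$, there is an adapted $q\in C_c^\infty(\mathcal O;[0,1])$ equal to $1$ near $\mathcal K$.

2. There are real smooth functions $a$ and $e_{ij}$ on $T^*O\setminus0$, all vanishing on the fibre over $x$, such that
$$\{h_i,a\}=h_i+\sum_je_{ij}h_j.\tag{1}$$

*Proof.* Take coordinates $(y,z)\in\mathbb R^m\times\mathbb R^k$ centred at $x$ in which $D$ has a frame

$$Z_i=\partial_{y_i}+\sum_l\gamma_{il}(y,z)\,\partial_{z_l},\qquad \gamma_{il}(0)=0.\tag{2}$$

Let $\eta_i=\xi(Z_i)$. By fatness, the matrix $\Omega=(\{\eta_i,\eta_j\})$ is invertible near $\Sigma$. Choose $\chi$ homogeneous of degree zero, equal to $1$ near $\Sigma$ and supported where $\Omega$ is invertible.

For (1), take an ordinary cutoff $\tilde q$ and form

$$\tilde q-\chi\sum_{j,l}(\Omega^{-1})_{jl}\{\eta_l,\tilde q\}\,\eta_j .$$

This is adapted, and equals $\tilde q$ wherever $\tilde q$ is locally constant. Compose it with a smooth map $\mathbb R\to[0,1]$ that fixes $0$ and $1$.

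For (2), let $\mathsf E=y\cdot\partial_y+2z\cdot\partial_z$ and $a_0=\xi(\mathsf E)$. Computing $[Z_i,\mathsf E]$ gives

$$\{\eta_i,a_0\}=\eta_i+\tau_i,\qquad \tau_i=\sum_l(\gamma_{il}-\mathsf E\gamma_{il})\,\xi(\partial_{z_l}).$$

The terms linear in $y$ cancel, so $\gamma_{il}-\mathsf E\gamma_{il}=O(|y|^2+|z|)$. These coefficients therefore vanish at $x$, as do their derivatives along the $Z_j$.

Set $\mathsf b=-\chi\Omega^{-1}\tau$ and $a=a_0+\sum \mathsf b_j\eta_j$. Then $a$ vanishes over $x$, and

$$\{\eta_i,a\}=\eta_i+\sum_j\Big(\{\eta_i,\mathsf b_j\}+\frac{(1-\chi)\tau_i\eta_j}{|\eta|^2}\Big)\eta_j .$$

The coefficients in parentheses are smooth and vanish over $x$.

Finally, $h_i=\sum t_{ij}\eta_j$ with $t_{ij}\in C^\infty(O)$, and conversely the $\eta_j$ are combinations of the $h_i$. The brackets $\{t_{ij},a\}$ vanish over $x$, because $\partial_\xi a$ does. This gives (1). $\square$

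Extend $g$ to a Riemannian metric, so that $p\le|\xi|$. Fix adapted cutoffs $q_0,q_1,q_2$ such that:

- $q_0=1$ near $\{\xi\in T_x^*M:\frac12\le|\xi|\le2\}$;
- $q_{j+1}=1$ near $\operatorname{supp}q_j$;
- $\frac14<|\xi|<4$ and $\|(e_{ij})\|\le\frac18$ on $\operatorname{supp}q_2$.

These choices can be made to depend smoothly on $x$, locally in $M$. All estimates below are therefore uniform in $x$.

**Lemma 3.** There is $c>0$ such that a geodesic with initial covector $(x,\xi)\in\{p=1\}$ does not return to $x$ for $0<|t|\le c|\xi|$.

*Proof.* Rescale the initial covector to have norm one. Then $p=1/|\xi|$ along the trajectory. Adaptedness gives $|\{p,q_0\}|\lesssim p$, so the trajectory stays in $\operatorname{supp}q_0$ for $|t|\le c|\xi|$. There (1) gives $\{p,a\}\ge\frac78p>0$. Thus $a\ne0$ for $t\ne0$, whereas $a=0$ over $x$. $\square$

## 5. The main estimate

Let $\mu$ be large, $\nu\in\{\mu/4,\mu/2,\mu,2\mu,\dots\}$ and $\hbar=1/\nu$. Let $\Psi$ denote the bounded families of $\hbar$-pseudodifferential operators microsupported in $\{\frac1{20}\le|\xi|\le20\}$. Estimates are uniform in $\mu$ and $\nu$.

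For even $l\ge0$, let $\mathcal H^l$ be the space with norm

$$\|u\|_l=\|(1+L/\mu^2)^{l/2}u\|\simeq\sum_{|I|\le l}\mu^{-|I|}\|Y^Iu\| .$$

The equivalence follows from (F1), with one integration by parts when $|I|$ is odd. Since $[Y_i,\Psi]\subset\Psi$, operators in $\Psi$ are bounded on every $\mathcal H^l$. Put

$$A_\nu=\mu^{m/2}\nu^{k/2}(1+\nu/\mu^2)^{-k}.$$

Then $A_\nu\gtrsim\nu^{-k}$ and $\sum_\nu A_\nu\lesssim\mu^{Q/2}$.

**Lemma 4.** Let $q$ be adapted, with compact support in $\{\frac14<|\xi|<4\}$. Let $G=\nu\,\mathrm{Op}_\hbar(q)$ and $f\in C_c^\infty(\mathbb R)$. Then, for all $j$ and $l$, the operator $\mathrm{ad}_G^jf(L/\mu^2):L^2\to\mathcal H^l$ is uniformly bounded. Moreover

$$\big\|\big(\mathrm{ad}_G^jf(L/\mu^2)\big)\,C\delta_x\big\|\lesssim A_\nu\qquad(C\in\Psi).\tag{3}$$

*Proof.* The operator $i[Y_i,\mathrm{Op}_\hbar(q)]\in\Psi$ has principal symbol $\{h_i,q\}=\sum c_{ij}h_j$. So it equals $\sum C_{ij}\hbar Y_j+\hbar C_i$, with $C_{ij},C_i\in\Psi$. That is,

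$$i[Y_i,G]=\sum_jC_{ij}Y_j+C_i.\tag{4}$$

Also $[G,\Psi]\subset\Psi$. Hence, for $j\ge1$, $\mathrm{ad}_G^j(L/\mu^2)$ is a sum of terms $\mu^{-2}CY^I$ with $C\in\Psi$ and $|I|\le2$. It is thus bounded from $\mathcal H^{l+2}$ to $\mathcal H^l$.

For bounded $z$, the resolvent $(L/\mu^2-z)^{-1}:\mathcal H^l\to\mathcal H^{l+2}$ has norm $O(1/|\operatorname{Im}z|)$. By the Helffer–Sjöstrand formula, $\mathrm{ad}_G^jf(L/\mu^2)$ is bounded from $\mathcal H^l$ to $\mathcal H^{l+2}$. Write $f=f\tilde f\cdots\tilde f$, with $\tilde f=1$ on $\operatorname{supp}f$. The Leibniz rule then gives the first assertion.

By duality, (3) follows if, for some $l$,

$$|Cu(x)|\lesssim A_\nu\|u\|_l\qquad(C\in\Psi).\tag{5}$$

Suppose first that $\nu\le\mu^2$. In the variables $y'=\mu y$, $z'=\nu z$,

$$\mu^{-1}Z_i=\partial_{y_i'}+\sum_l\frac\nu\mu\,\gamma_{il}(y'/\mu,z'/\nu)\,\partial_{z'_l}.$$

The coefficients are bounded in $C^\infty$ on the unit box, because $\gamma_{il}(0)=0$. The Sobolev inequality on that box gives

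$$|v(x)|\lesssim\mu^{m/2}\nu^{k/2}\sum_{|\beta|+|I|\le\dim M}\|(\nu^{-1}\partial_z)^\beta(\mu^{-1}Z)^Iv\|_{L^2(O)} .\tag{6}$$

Take $v=Cu$, commute the $Z_i$ through $C$, and absorb the factors $\nu^{-1}\partial_z$ into $\Psi$. This gives (5).

Now let $\nu>\mu^2$. Since $D$ has step two, every vector field is a combination of the $Y^I$ with $|I|\le2$. So (6), with $\mu^2$ in place of $\nu$, gives $|v(x)|\lesssim\mu^{Q/2}\|v\|_l$.

Let $\Delta=\nabla^*\nabla$ be the Riemannian Laplacian, with the adjoint taken for $\mathrm{vol}$. By ellipticity, $C=C'(\nu^{-2}\Delta)^k+O(\hbar^\infty)$ with $C'\in\Psi$. Hence $\|Cu\|_l\lesssim(\mu^2/\nu)^{2k}\|u\|_{l+4k}$, and (5) follows. $\square$

Fix a real $\beta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\beta(2^{-j}s)^2=1$ for $s>0$. Put $B_\nu=\beta(\sqrt\Delta/\nu)$. Let $w_\nu$ denote either $B_\nu\delta_x$ or $B_\nu^2\delta_x$.

**Proposition 5.** There are $c,\delta\in(0,\frac18)$ with the following property. Let $f\in C_c^\infty((1-\delta,1+\delta))$, $\nu'\le\nu$ and $|\sigma|\le c\nu$. Then for every $K$,

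$$\big|\langle e^{-i\sigma P/\mu}f(P/\mu)w_\nu,w_{\nu'}\rangle\big|\lesssim A_\nu A_{\nu'}(1+|\sigma|)^{-K}.$$

*Proof.* Let $\psi$ be smooth and nondecreasing, equal to $s$ on $[\frac12,2]$, and constant on $[0,\frac14]$ and on $[4,\infty)$. Put $H=\psi(P/\mu)$. Then $H$ is a constant plus a $C_c^\infty$ function of $L/\mu^2$, so Lemma 4 applies to it. The vector to be studied is

$$u(\sigma)=e^{-i\sigma H}f(H)w_\nu .$$

Put $J_0=\mathrm{Op}_\hbar(q_0)$ and $J_1=\mathrm{Op}_\hbar(q_1)$.

*Step 1: confinement.* We have $(J_0-1)w_\nu=O(\hbar^\infty)$, and $\|w_\nu\|$ is polynomially bounded in $\nu$. Apply Lemma 1 to $\pm H$, with

$$G=\nu J_0,\quad W=0,\quad\theta=-\|[H,G]\|,\quad S=\nu,$$

and with thresholds $a=\frac34\nu$ and $b=\frac12\nu$. By Lemma 4, $\theta$ is bounded. So, for small $c$,
$$1_{J_0\le1/2}\,e^{-i\sigma H}w_\nu=O(\hbar^\infty)\qquad(|\sigma|\le2c\nu).$$

By Fourier inversion of $f$, the same holds for $u(\sigma)$ when $|\sigma|\le c\nu$. Thus $u(\sigma)=J_0v+O(\hbar^\infty)$ with $\|v\|\le2\|u(\sigma)\|$. Consequently

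$$(1-J_1)u(\sigma)=O(\hbar^\infty)\qquad(|\sigma|\le c\nu).\tag{7}$$

If $\nu'\le\nu/16$, then $J_0w_{\nu'}=O(\hbar^\infty)$ and the proposition follows. From now on let $\nu'\ge\nu/8$. Then $B_{\nu'}\in\Psi$ and $A_{\nu'}\simeq A_\nu$.

*Step 2: a positive commutator.* Take $G=\nu\,\mathrm{Op}_\hbar(q_2a)$, with $a$ from Lemma 2. By (1) and (4),

$$i[Y_i,G]=Y_i+\sum_jE_{ij}Y_j+C_i .$$

Here the matrix $E$ is bounded, and its principal symbol is $(e_{ij})$ near $\operatorname{supp}q_1$. So $\|EJ_1\|\le\frac14$ for small $\hbar$. Write $Yv=(Y_iv)_i$ and split $E=EJ_1+E(1-J_1)$. Then, for a constant $C_0$,

$$\langle i[L,G]v,v\rangle=2\operatorname{Re}\sum_i\langle i[Y_i,G]v,Y_iv\rangle\ge\|Yv\|^2-C_0\|(1-J_1)Yv\|^2-C_0\|v\|^2.\tag{8}$$

Let $F=\tilde f(H)$, where $\tilde f\in C_c^\infty((1-2\delta,1+2\delta);[0,1])$ equals $1$ on $[1-\delta,1+\delta]$. Let $v=Fu$, with $u\in L^2$ arbitrary. Then $\|Yv\|\ge(1-2\delta)\mu\|v\|$.

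Commuting $Y_i$ with $J_1$ and integrating by parts gives

$$\|(1-J_1)Y_iv\|^2=\langle(1-J_1)v,\,Y_i^*(1-J_1)Y_iv\rangle+O(\mu)\|v\|^2\lesssim\mu^2\|(1-J_1)v\|\,\|v\|+\mu\|v\|^2.$$

Since $Lv=\mu^2H^2v$, we also have

$$\mu^{-2}\langle i[L,G]v,v\rangle=2\operatorname{Re}\langle i[H,G]v,Hv\rangle\le2\langle i[H,G]v,v\rangle+4\delta\|[H,G]\|\,\|v\|^2 .$$

The bound on $[H,G]$ does not depend on $\delta$. For small $\delta$ and large $\mu$, (8) therefore yields

$$\langle i[H,G]v,v\rangle\ge\tfrac13\|v\|^2-C_1\|(1-J_1)v\|\,\|v\| .$$

Replacing $v$ by $u$ costs $O(\|(1-F)u\|\,\|u\|)$. By the Cauchy–Schwarz inequality,

$$i[H,G]+W\ge\tfrac14,\qquad W=C_2\big((1-J_1)^2+(1-F)^2\big).$$

All $\mathrm{ad}_G^jW$ are bounded, by Lemma 4. Since $Fu(\sigma)=u(\sigma)$, (7) gives $Wu(\sigma)=O(\hbar^\infty)$ for $|\sigma|\le c\nu$.

*Step 3: the initial data.* Let $C\in\Psi$. The principal symbol of $\hbar GC$ vanishes on $T_x^*M$. Hence $\hbar GC=\sum_lC_l\,x_l+\hbar C'$, where $C_l,C'\in\Psi$ and the $x_l$ are smooth functions vanishing at $x$. Thus $GC\delta_x=C'\delta_x$. Iterating this, and using the Leibniz rule and (3), we get

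$$\|G^ju(0)\|+\|G^jFw_{\nu'}\|\lesssim A_\nu\qquad(j\ge0).$$

So, for $\sigma\ge1$, the parts of $u(0)$ and $Fw_{\nu'}$ on which $|G|\ge\sigma/16$ have norm $O(A_\nu\sigma^{-\infty})$.

Apply Lemma 1 with $S=\sigma$, $\theta=\frac14$ and thresholds $a=-\sigma/16$, $b=\sigma/16$. It gives

$$1_{G\le\sigma/16}\,u(\sigma)=O(A_\nu\sigma^{-\infty})\qquad(1\le\sigma\le c\nu).$$

Pairing $u(\sigma)$ with $Fw_{\nu'}$ proves the estimate for $\sigma\ge1$. For $\sigma\le-1$, use $(-H,-G)$. For $|\sigma|\le1$, use the norm bounds with $j=0$. $\square$

We decrease $c$ so that Lemma 3 holds with the same constant.

## 6. Smooth functions of $P$

The next lemma is a version of the classical nilpotent approximation (compare [Mé, CHT2]), with control of the dependence on the test function.

**Lemma 6.** For even Schwartz functions $\varphi$ and every $K$, uniformly in $x$,

$$\varphi(P/\mu)(x,x)=\sum_{l<K}\mu^{Q-2l}\,\mathcal U_l(\varphi)+O\big(\mu^{Q-2K}\|\varphi\|_{(K)}\big),$$

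where $\|\cdot\|_{(K)}$ is a Schwartz seminorm. There are bounded functions $a_l$ such that

$$\mathcal U_l(\varphi)=a_l(x)\int_0^\infty\varphi(s)s^{Q-1-2l}\,ds$$

whenever $l=0$ or $\varphi$ vanishes near $0$.

*Proof.* We show that the even function $\Gamma_\varphi(\epsilon)=|\epsilon|^Q\varphi(\epsilon P)(x,x)$ extends smoothly across $\epsilon=0$, with each derivative on $[-1,1]$ bounded by a seminorm of $\varphi$. Taylor's formula then gives the expansion.

In the coordinates (2), let $d_\epsilon(y,z)=(\epsilon y,\epsilon^2z)$. On the ball of radius $3$, the fields $\epsilon\, d_\epsilon^*X_i$ and the density $|\epsilon|^{-Q}d_\epsilon^*\mathrm{vol}$ extend smoothly to $\epsilon=0$. These fields and their first brackets span.

Embed the ball in a torus and extend the density. Cut the fields off outside radius $2$, and add the coordinate fields multiplied by a function that vanishes exactly on the closed unit ball. This gives a smooth family $L_\epsilon$, $|\epsilon|\le\epsilon_1$, of Hörmander sub-Laplacians. By (F2), there is $t_1>0$ such that

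$$\Gamma_\varphi(\epsilon)=\varphi(\sqrt{L_\epsilon})(0,0)\qquad\text{if }\operatorname{supp}\hat\varphi\subset[-t_1,t_1].$$

The wave propagators of $L_\epsilon$ commute with $L_\epsilon$. So, by (F1), for each $s$ they map some $H^{s'}$ to $H^s$ with polynomial growth in $t$. By Duhamel's formula, so does each of their $\epsilon$-derivatives. Also $\partial_\epsilon^j(1+L_\epsilon)^{-K}$ gains at least $K\varkappa-2j$ derivatives. Write

$$\varphi(\sqrt{L_\epsilon})\delta_0=\frac1{2\pi}\int\hat\varphi_K(t)\cos(t\sqrt{L_\epsilon})\,(1+L_\epsilon)^{-K}\delta_0\,dt,\qquad\varphi_K=(1+s^2)^K\varphi .$$

For large $K$, this proves the claim on $|\epsilon|\le\epsilon_1$ when $\operatorname{supp}\hat\varphi\subset[-t_1,t_1]$. For $|\epsilon|\ge\epsilon_1$, each derivative of $\Gamma_\varphi$ is at most $|\epsilon|^Q$ times a seminorm, because $N(x,\lambda)$ grows polynomially.

For general $\varphi$, decompose $\hat\varphi$ dyadically. This gives $\varphi=\sum_{j\ge0}\varphi_j(2^j\,\cdot)$, where $\operatorname{supp}\hat\varphi_j\subset[-t_1,t_1]$. Each seminorm of $\varphi_j$ is bounded by any given power of $2^{-j}$ times a seminorm of $\varphi$. So $\Gamma_\varphi(\epsilon)=\sum2^{-jQ}\Gamma_{\varphi_j}(2^j\epsilon)$ converges in $C^\infty([-1,1])$, with the required bounds.

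Uniqueness of the expansion gives $\mathcal U_l(\varphi(t\,\cdot))=t^{2l-Q}\mathcal U_l(\varphi)$. This determines the form of $\mathcal U_l$ away from $0$. Finally $\mathcal U_0$ is positive, hence a measure, and homogeneity excludes an atom at $0$. $\square$

## 7. Proofs of Theorems A and B

Fix $f\in C_c^\infty((1-\delta,1+\delta);[0,1])$ equal to $1$ near $1$. Let $C$ be a $\mu^{-1}$-pseudodifferential operator with compact microsupport disjoint from $\{|p-1|\le\delta\}$. By ellipticity,

$$C\phi_j=O(\mu^{-\infty})\ \text{ in }C^\infty\qquad\text{if }|\mu_j/\mu-1|\le\delta.\tag{9}$$

This applies to $1-\sum_{\nu\ge\mu/4}B_\nu^2$, which is microsupported in $\{|\xi|\le\frac14\}$.

### Proof of Theorem B

Put $\lambda=\mu^2$ and $w_\nu=B_\nu^2\delta_x$. Define measures on $\mathbb R$ by

$$\mathfrak m_{\nu\nu'}(\Phi)=\langle(f\Phi)(P/\mu)w_\nu,w_{\nu'}\rangle .$$

By (9), their sum is $(f\Phi)(P/\mu)(x,x)+O(\mu^{-\infty}\|\Phi\|_\infty)$. By conjugate symmetry we may assume $\nu'\le\nu$.

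The measure $\mathfrak m_{\nu\nu}$ is positive. Test it on $\rho_+(c\nu(\cdot-s))$, where $\rho_+\ge1_{[-1,1]}$ and $\hat\rho_+\in C_c^\infty((-1,1))$. Proposition 5 gives $\mathfrak m_{\nu\nu}(I)\lesssim A_\nu^2/\nu$ for every interval $I$ of length $1/\nu$. By the Cauchy–Schwarz inequality in the eigenfunction expansion,

$$|\mathfrak m_{\nu\nu'}|(I)\lesssim A_\nu A_{\nu'}(\nu\nu')^{-1/2}\qquad(|I|\le1/\nu).\tag{10}$$

Let $\hat\rho\in C_c^\infty((-1,1))$ be real, even and equal to $1$ near $0$. Put $\rho_S(s)=S\rho(Ss)$, $\Theta=1_{(-\infty,1]}$ and $\Theta_S=\Theta*\rho_S$. Then $|\Theta-\Theta_S|(s)\lesssim(1+S|s-1|)^{-2}$. So (10) gives

$$|\mathfrak m_{\nu\nu'}(\Theta-\Theta_{c\nu})|\lesssim A_\nu A_{\nu'}(\nu\nu')^{-1/2}.$$

Take $S=\mu^\epsilon$, with $0<\epsilon<1$. The Fourier transform of $\Theta_{c\nu}-\Theta_S$ is bounded and supported where $S\lesssim|\sigma|\le c\nu$. So Proposition 5 gives
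$$\mathfrak m_{\nu\nu'}(\Theta_{c\nu}-\Theta_S)=O(A_\nu A_{\nu'}\mu^{-\infty}).$$

Sum over $\nu$ and $\nu'$. With $\varphi=(1-f)\Theta+f\Theta_S$, extended evenly from $[0,\infty)$, we obtain

$$N(x,\mu^2)=\varphi(P/\mu)(x,x)+O\Big(\big(\textstyle\sum_\nu A_\nu\nu^{-1/2}\big)^2\Big).$$

The error is $O(\mu^{Q-2})$ for $k\ge2$, and $O(\mu^{Q-2}\log^2\mu)$ for $k=1$.

Choose $\epsilon$ so small that $\|\varphi\|_{(2)}\lesssim\mu^2$. We have $\mathcal U_0(\varphi)=a_0(x)/Q+O(S^{-\infty})$ and $\mathcal U_1(\varphi)=O(1)$. Lemma 6 now gives the pointwise law, with $c(x)=a_0(x)/Q$.

For $N(\lambda)$, use $w_\nu=B_\nu\delta_x$ instead. By (9) and cyclicity of the trace,

$$\operatorname{Tr}(f\Phi)(P/\mu)=\sum_\nu\int_M\mathfrak m_{\nu\nu}(\Phi)\,d\mathrm{vol}(x)+O(\mu^{-\infty}\|\Phi\|_\infty).$$

Only diagonal terms occur. For $k=1$ the error is therefore $\sum_\nu A_\nu^2/\nu\lesssim\mu^{Q-2}\log\mu$. $\square$

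### Proof of Theorem A

For Schwartz $\rho$, the kernel of $(1-f(P/\mu))\rho(\mu-P)$ is $O(\mu^{-\infty})$. So we may insert or remove the factor $f(P/\mu)$. Recall that
$$\rho(\mu-P)=\frac1{2\pi}\int\hat\rho(t)e^{it(\mu-P)}\,dt.$$

*Part 3.* Summing Proposition 5 over $\nu$ and $\nu'$ gives

$$\big|\big(e^{-itP}f(P/\mu)\big)(x,x)\big|\lesssim\mu^Q(1+\mu|t|)^{-K}\qquad(|t|\le t_0:=c/4).$$

Up to $O(\mu^{-\infty})$, we may therefore replace $\hat\rho(t)$ by $\hat\rho(\mu t/S)$, where $S=\mu^\epsilon$. The result is $\mu^{-1}\varphi(P/\mu)(x,x)$, with $\varphi(s)=f(s)\rho_S(1-s)$ for $s\ge0$. We have $\mathcal U_l(\varphi)=a_l(x)+O(S^{-\infty})$. Apply Lemma 6, choosing $\epsilon$ small in terms of the desired order.

*Parts 1 and 2.* By Lemma 3, closed geodesics of length at most $T$ lie in $\{|\xi|\le T/c\}$ and have length at least $c$. This gives the compactness assertion.

Let $\hat\rho\in C_c^\infty((-T,T)\setminus0)$, and fix a power of two $\Lambda\ge\max(1,8T/c)$. For $\nu\ge\Lambda\mu$, Proposition 5 applies on all of $\operatorname{supp}\hat\rho$, with $\sigma=\mu t$. It gives

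$$\operatorname{Tr}\big[B_\nu f(P/\mu)\rho(\mu-P)B_\nu\big]=O(A_\nu^2\mu^{-\infty}).$$

The remaining operator $1-\sum_{\nu\ge\Lambda\mu}B_\nu^2$ is $\mu^{-1}$-pseudodifferential. It is microsupported in $\{|\xi|\le\Lambda\}$ and equals $1$ on $\{|\xi|<\Lambda/2\}$. By (9) we may cut it off further, to an operator $C$ with compact microsupport in $\{\frac12\le p\le2\}$. Then $C=1$ near all closed geodesics of length at most $T$, and

$$\operatorname{Tr}\rho(\mu-P)=\operatorname{Tr}[\rho(\mu-P)C]+O(\mu^{-\infty}).$$

The flow of $p$ is complete on $\{p>0\}$, since $|\dot\xi|\lesssim|\xi|$. The flow-out of $\mathrm{WF}(C)$ for $|t|\le T$ is therefore compact and disjoint from $\Sigma$. Choose a classical first-order operator $E$ that is elliptic on $\Sigma$ and microlocally zero near the cone over this flow-out. Then $\tilde P=(L+E^*E)^{1/2}$ is classical and elliptic.

By Egorov's theorem, $E^*E\cos(t\tilde P)C=O(\mu^{-\infty})$ for $|t|\le T$. By Duhamel's formula, $(\cos tP-\cos t\tilde P)C=O(\mu^{-\infty})$. This holds in trace norm, as one sees by inserting a larger compact cutoff on the right. Since $\rho(\mu+P)$ and $\rho(\mu+\tilde P)$ are negligible,

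$$\operatorname{Tr}\rho(\mu-P)=\operatorname{Tr}[\rho(\mu-\tilde P)C]+O(\mu^{-\infty}).$$

Near the flow-out, $\tilde P$ has principal symbol $p$. Its subprincipal symbol vanishes there, because $L$ is a real symmetric second-order differential operator. Also $\oint_\gamma\xi\,dx=\ell_\gamma$. So (F3) gives part 2.

If $\operatorname{supp}\hat\rho$ contains no $\pm\ell_\gamma$, then (F3) gives rapid decay as $\mu\to+\infty$. Rapid decay as $\mu\to-\infty$ is automatic, since $P\ge0$. This proves part 1. $\square$

## 8. Proof of Theorem C

Let $\Sigma^+=\{t\alpha_x:t>0\}$ and $r(t\alpha_x)=t$. The Hamiltonian flow of $r$ on the symplectic manifold $\Sigma^+$, restricted to $\{r=1\}\cong M$, is the Reeb flow. Put

$$\kappa=\min_{x,j}b_j(x)\in(0,1],\qquad\Sigma'=\{|r-1|<\kappa/4\}\subset\Sigma^+ .$$

In this section $\hbar=1/\lambda$, and operators act on half-densities. A *window eigenfunction* is a $\phi_j$ with $|\lambda_j-\lambda|\le2\sqrt\lambda$.

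### Reduction to the lowest Landau level

**Lemma 7.** Let $\mathcal K\subset\Sigma'$ be a point, a compact embedded arc or an embedded circle. A neighbourhood of $\mathcal K$ in $\Sigma'$ can be identified symplectically with an open subset of $T^*\mathcal N$, where $\mathcal N$ is $\mathbb R^{n+1}$ or $S^1\times\mathbb R^n$.

Let $L^2(\mathcal N)$ consist of sections of a suitable flat unitary line bundle. There are uniformly bounded operators $U:L^2(\mathcal N)\to L^2(M)$, and a self-adjoint $\hbar$-pseudodifferential operator $R$ on $\mathcal N$ with principal symbol $r$ near $\mathcal K$, such that:

1. $U^*U=1$ and $\hbar LU=UR$ microlocally near $\mathcal K$.

2. If $C$ is pseudodifferential of order zero on $M$, then $U^*CU$ is pseudodifferential. Also $CU=UC_{\mathcal N}+O(\hbar^{1/2})$, where $C_{\mathcal N}$ quantizes the restriction to $\Sigma$ of the symbol of $C$. If $C'$ acts on $\mathcal N$ and $\mathrm{WF}(C')\cap\mathrm{WF}(C)=\emptyset$, then $CUC'=O(\hbar^\infty)$.

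3. $UU^*\phi=\phi$ microlocally near $\mathcal K$, uniformly over window eigenfunctions $\phi$.

For a continuous family $(g_s,\mathrm{vol}_s)$, the estimates are locally uniform in $s$.

*Proof.* Symplectic vector bundles over $\mathcal K$ are trivial. By the isotropic and symplectic neighbourhood theorems, a neighbourhood of $\mathcal K$ in $T^*M$ is symplectomorphic to an open subset of $T^*\mathbb R^n\times T^*\mathcal N$. We write its points as $(w,\zeta)$, with $\Sigma=\{w=0\}$.

In the circle case, translate in the fibres of $T^*S^1$ so that this map preserves the action of $\mathcal K$, and choose the flat bundle to cancel the Maslov bundle. The map is then quantized by a microlocally unitary Fourier integral operator, which does not depend on $g$. We conjugate by it, and cut off all symbols away from $\mathcal K$.

Write $h_i=\ell_{i,\zeta}(w)+O(|w|^2)$, with $\ell_{i,\zeta}$ linear. For a $g$-orthonormal frame, the brackets of these linear forms are $\xi([X_i,X_j])$. The harmonic oscillator $\mathcal L_0(\zeta)=\sum_i(\ell_{i,\zeta}^{\rm Weyl})^2$ on $L^2(\mathbb R^n)$ thus has eigenvalues
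$$r\sum_j(2l_j+1)b_j,\qquad l_j\in\{0,1,2,\dots\}.$$

Its lowest eigenvalue is $r$, and is simple. The normalized ground state $\Upsilon_0(\zeta)$ is an even Gaussian; we take it positive at the origin. On $\Sigma'$, the other eigenvalues are at least $(1+2\kappa)(1-\kappa/4)\ge1+\kappa$.

Rescale the variable in $\mathbb R^n$ unitarily by $\hbar^{1/2}$. A compactly supported symbol $\Upsilon(\zeta)$ with values in $\mathcal S(\mathbb R^n)$ defines an operator $\mathrm{Op}(\Upsilon):L^2(\mathcal N)\to L^2(\mathbb R^n\times\mathcal N)$. For a pseudodifferential operator $C$, Taylor's formula in $w$ and the composition formula in $\zeta$ give

$$C\,\mathrm{Op}(\Upsilon)\sim\sum_{j\ge0}\hbar^{j/2}\,\mathrm{Op}(\mathcal C_j\Upsilon).\tag{11}$$

Here $\mathcal C_0$ is the principal symbol of $C$ at $w=0$. Each $\mathcal C_j$ is a differential operator, with coefficients polynomial on $\mathbb R^n$, and has parity $(-1)^j$ under the reflection $-\mathrm{id}$ of $\mathbb R^n$.

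For $C=\hbar Y_i$ and for its adjoint, $\mathcal C_0=0$ and $\mathcal C_1=\ell_{i,\zeta}^{\rm Weyl}$. Thus $\hbar L$ acts as $\sum\hbar^{j/2}\mathcal L_j$, with $\mathcal L_0$ as above and $\mathcal L_j$ of parity $(-1)^j$.

We solve $\hbar L\,\mathrm{Op}(\Upsilon)=\mathrm{Op}(\Upsilon)\,\mathrm{Op}(\mathsf r)$, with $\Upsilon\sim\sum\hbar^{j/2}\Upsilon_j$ and $\mathsf r\sim r+\sum_{j\ge1}\hbar^{j/2}r_j$. At order $j$ the equation is

$$(\mathcal L_0-r)\Upsilon_j=r_j\Upsilon_0+\big(\text{a known term of parity }(-1)^j\big).$$

Choose $r_j$ to make the right side orthogonal to $\Upsilon_0$. The solution $\Upsilon_j\perp\Upsilon_0$ is Schwartz, is smooth in $\zeta$, and has parity $(-1)^j$. For odd $j$ we get $r_j=0$.

By parity, $\mathrm{Op}(\Upsilon)^*\mathrm{Op}(\Upsilon)$ has a classical symbol, which is $1+O(\hbar)$ near $\mathcal K$. Let $U$ be $\mathrm{Op}(\Upsilon)$ times a microlocal inverse square root of this operator, and put $R=U^*\hbar LU$. This gives (1). Statement (2) follows from (11).

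For (3), put $E=\hbar\lambda_j=1+O(\hbar^{1/2})$ and $\psi=\phi-UU^*\phi$. By (1) and its adjoint,

$$(\hbar L-E)\psi=0,\qquad U^*\psi=0\qquad\text{microlocally near }\mathcal K.\tag{12}$$

Let $\|v\|_*^2=\|v\|^2+\hbar\|Yv\|^2$. Fix $\zeta_0\in\mathcal K$ and $\epsilon>0$. The function $h_i-\ell_{i,\zeta_0}(w)$ is a combination of the $h_j$ with coefficients vanishing at $(0,\zeta_0)$. So, for $v$ microlocalized close enough to that point, and up to $O(\hbar^\infty)$,

$$\|(\hbar^{1/2}Y_i-\ell_{i,\zeta_0}^{\rm Weyl})v\|\le\epsilon\|v\|_*,\qquad\|U^*v-\langle v,\Upsilon_0(\zeta_0)\rangle_{L^2(\mathbb R^n)}\|\le\epsilon\|v\| .$$

The spectral gap of $\mathcal L_0(\zeta_0)$ now gives
$$\hbar\langle Lv,v\rangle\ge(1+\kappa)(\|v\|^2-\|U^*v\|^2)-O(\epsilon)\|v\|_*^2.$$
For small $\epsilon$ it follows that

$$\|v\|_*\lesssim\|(\hbar L-E)v\|+\|U^*v\|+O(\hbar^\infty).\tag{13}$$

Take $v=C\psi$, with $C$ microsupported near $(0,\zeta_0)$. Let $C'$ be a slightly larger cutoff, equal to $1$ near $\mathrm{WF}(C)$. The commutator $[\hbar L,C]$ has the form $\hbar(\sum C_iY_i+C_0)$, with coefficients of order zero microsupported in $\mathrm{WF}(C)$. So (2), (12) and (13) give

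$$\|C\psi\|_*\lesssim\hbar^{1/2}\|C'\psi\|_*+O(\hbar^\infty).$$

Iterating with nested cutoffs proves (3).

At each order, the construction and the estimates involve only finitely many derivatives of $(g,\mathrm{vol})$ and the spectral gap. This gives the uniformity in $s$. $\square$

### A trace formula for the Reeb flow

Window eigenfunctions are microlocally $O(\hbar^\infty)$ where $p\ne0$, because $\hbar^2(L-\lambda_j)$ is elliptic there. They are also microlocally $O(\hbar^\infty)$ on $\Sigma'\setminus\{r=1\}$. Indeed, $R-E$ is elliptic there, so $U^*\phi$ is negligible, and Lemma 7(3) applies.

Choose a self-adjoint $\Xi$ with compact microsupport in $T^*M\setminus0$ that meets $\Sigma$ only inside $\Sigma'$, and with $\Xi=1$ microlocally near $\{r=1\}$. By the preceding paragraph, window eigenfunctions satisfy

$$[L,\Xi]\phi=O(\hbar^\infty),\qquad(\Xi^2-\Xi)\phi=O(\hbar^\infty).\tag{14}$$

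For the same reason,

$$\mathcal I(\lambda)=\operatorname{Tr}[\rho(\lambda-L)\,\Xi],\qquad\hat\rho\in C_c^\infty((0,\infty)),$$

is independent of the choice of $\Xi$, modulo $O(\lambda^{-\infty})$.

**Proposition 8.** If no Reeb period lies in $\operatorname{supp}\hat\rho$, then $\mathcal I(\lambda)=O(\lambda^{-\infty})$. If the only period there is a simple period $T$, with orbit $\gamma$, then

$$\lim_{\lambda\to\infty}|\mathcal I(\lambda)|=\frac{T^\#\,|\hat\rho(T)|}{2\pi\,|\det(I-\mathcal P_\gamma)|^{1/2}}.$$

*Proof.* Let $\operatorname{supp}\hat\rho\subset(0,T')$. A Reeb trajectory of duration $T'$ traces an embedded arc or circle, so Lemma 7 applies to it.

Up to a term microsupported off $\{r=1\}$, whose contribution is negligible, write $\Xi$ as a finite sum of operators $C$. Choose each $C$ so that the flow-out of $\mathrm{WF}(C)\cap\Sigma$ for $0\le t\le T'$ lies in one neighbourhood given by Lemma 7. In the second case, let one $C$ equal $1$ near $\gamma$, and let the others vanish there.

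By Lemma 7(3), $\rho(\lambda-L)C=\rho(\lambda-L)UU^*C$ up to $O(\hbar^\infty)$ in trace norm. By Lemma 7(1) and (2), Egorov's theorem and Duhamel's formula,

$$e^{-itL}UU^*C=Ue^{-itR/\hbar}U^*C+O(\hbar^\infty)\qquad(0\le t\le T').$$

Therefore
$$\operatorname{Tr}[\rho(\lambda-L)C]=\operatorname{Tr}[\rho((1-R)/\hbar)\,U^*CU]+O(\hbar^\infty).$$
The operator $U^*CU$ is microlocally $0$ or $1$ wherever $C$ is. Apply (F3). $\square$

### Invariance under isospectral deformations

**Proposition 9.** For the family in Theorem C, $\mathcal I_s(\lambda)-\mathcal I_0(\lambda)=O(\lambda^{-\infty})$.

*Proof.* It suffices to work on a short interval of $s$. There one cutoff $\Xi$ serves for all $s$, and (14) holds uniformly.

Fix $K>n+1$. Split the common spectrum into clusters at all gaps of length at least $\lambda^{-K}$. There are $O(\lambda^{n+1})$ eigenvalues below $2\lambda$. So each cluster that meets $[\lambda-\sqrt\lambda,\lambda+\sqrt\lambda]$ has diameter $O(\lambda^{n+1-K})$. The other clusters contribute $O(\lambda^{-\infty})$ to $\mathcal I_s(\lambda)$.

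Let $\Pi_s$ be the spectral projector of $L_s$ for a cluster meeting that interval. It is norm-continuous in $s$, because the quadratic forms of the $L_s$ have a common domain and vary continuously.

The first estimate in (14) and the gaps give $(1-\Pi_s)\Xi\Pi_s=O(\lambda^{-\infty})$. With the second estimate,

$$(\Pi_s\Xi\Pi_s)^2=\Pi_s\Xi\Pi_s+O(\lambda^{-\infty}).$$

Hence $\operatorname{Tr}(\Pi_s\Xi)$ lies within $O(\lambda^{-\infty})$ of an integer. By continuity, for large $\lambda$ this integer does not depend on $s$.

Replacing $\rho(\lambda-\cdot)$ by a constant on each such cluster changes $\mathcal I_s(\lambda)$ by $O(\lambda^{2n+2-K})$. So $\mathcal I_s(\lambda)$ is independent of $s$ up to that error. Since $K$ is arbitrary, the proposition follows. $\square$

### Proof of Theorem C

*Part 1.* The set of Reeb periods is closed in $(0,\infty)$, and a simple period is isolated in it. Suppose that $T$ is a simple period for one value of $s$ and is not a period for another. Take $\hat\rho$ supported close to $T$, with $\hat\rho(T)=1$. Then Propositions 8 and 9 contradict each other.

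*Part 2.* By structural stability, the closed orbits persist and are all nondegenerate. Their periods $T_\gamma(s)$ are smooth, and only finitely many lie below any bound. Write $\dot\alpha_s=f_s\alpha_s$. Closed Reeb orbits are critical points of the action, so

$$\dot T_\gamma(s)=\int_\gamma f_s\,dt .$$

In particular, the functions $\log T_\gamma$ have a common Lipschitz constant $C_0$.

Let $s_\gamma$ be the largest $s$ such that $T_\gamma$ is constant on $[0,s]$, and suppose that $s_\gamma<1$. If $T_\gamma(s_\gamma)$ were simple, part 1 would make $T_\gamma$ constant near $s_\gamma$, since no other period is nearby. So there is $\gamma'\ne\gamma$ with $T_{\gamma'}(s_\gamma)=T_\gamma(0)$. The periods at $s=0$ are distinct, so $s_{\gamma'}<s_\gamma$. Moreover

$$|\log T_{\gamma'}(0)-\log T_\gamma(0)|\le C_0(s_\gamma-s_{\gamma'}).$$

Iterating produces infinitely many distinct orbits with periods at most $e^{C_0}T_\gamma(0)$ at $s=0$. This is impossible. So every $T_\gamma$ is constant, and $f_s$ integrates to zero over every closed orbit.

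A contact Anosov flow on a connected manifold is transitive. By the Livšic theorem with smooth dependence on parameters [LMM], $f_s=\mathcal R_su_s$ for a smooth family of functions $u_s$, where $\mathcal R_s$ is the Reeb field.

The contact vector field $V_s$ with $\alpha_s(V_s)=-u_s$ satisfies $\mathcal L_{V_s}\alpha_s=-f_s\alpha_s$. Its flow $\Phi_s$ therefore satisfies $\frac d{ds}\Phi_s^*\alpha_s=0$. $\square$
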